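# An h-principle for balanced Spin(7)-structures and for the prescribed Lee form

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Spin(7)-structure is balanced exactly when its unit spinor is harmonic. We solve this equation, and more generally prescribe the Lee form, on every closed 8-manifold that has a Spin(7)-structure. The space of solutions is weakly homotopy equivalent to the space of all Spin(7)-structures, and it is $C^\alpha$-dense in that space if and only if $\alpha\le 1/2$. The method also gives harmonic spinors of constant length on all closed spin manifolds of dimensions 5, 6 and 7.

## 1. Introduction

The *Lee form* $\theta(\Omega)$ of a Spin(7)-structure $\Omega$ is defined by $d\Omega-\theta(\Omega)\wedge\Omega\in\Lambda^5_{48}$. The structure is *balanced* if $\theta(\Omega)=0$. This is one of the two pure classes of Fernández [F].

### Previous results

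Let $\eta$ be the unit spinor defining $\Omega$, and let $D$ be the Dirac operator. The main theorem of Martín-Merchán [MM, Theorem 1.1 and §4] characterises the Fernández classes by equations for $\eta$ and gives
$$D\eta=\tfrac78\,\theta(\Omega)\cdot\eta. \tag{1}$$
In particular, $\Omega$ is balanced if and only if $D\eta=0$; see also Ivanov [I]. The theorem does not say which manifolds carry solutions, or which Lee forms occur.

Apart from torsion-free structures, the compact balanced examples I know of come from special constructions. These include circle bundles (Martín Cabrera [MC], Fowdar [Fo]), quotients of quasi abelian Lie groups [MM], and nilmanifolds (Bazzoni, Martín-Merchán and Muñoz [BMM], who also survey the earlier examples).

There are h-principles for coclosed $G_2$-structures (Crowley and Nordström [CN]) and for other closed stable forms (Mayther [Ma]). They do not apply here, because the Spin(7) form is not stable and balance is not a closedness condition.

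Metrics with a nonzero harmonic spinor exist on all closed spin manifolds of dimension at least 6, by Crowley, Schick and Steimle [CSS], following Hitchin [H] and Bär [B]. Farinelli's preprint [Fa] asserts this in dimension at least 4. These results do not control the zeros of the spinor, so they do not produce G-structures.

### New results

Manifolds are closed, connected and oriented. Sections are smooth, and a *family* is a map that is continuous for the $C^\infty$ topology. Let $\mathcal S$ be the space of Spin(7)-structures on $M^8$. For a 1-form $\beta$, put $\mathcal S_\beta=\{\Omega\in\mathcal S:\theta(\Omega)=\beta\}$.

**Theorem 1.** Let $P=[0,1]^k$ with $k\ge0$. Let $\Omega_p\in\mathcal S$ and $\beta_p\in\Omega^1(M)$ be families over $P$, and let $\varepsilon>0$. There is a family $\Omega'_p\in\mathcal S$ with
$$\theta(\Omega'_p)=\beta_p,\qquad \|\Omega'_p-\Omega_p\|_{C^{1/2}}<\varepsilon\qquad\text{for all }p.$$
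It agrees with $\Omega_p$ on the set $\{p:\theta(\Omega_p)=\beta_p\}$, and it is homotopic to $\Omega_p$ relative to this set.

**Theorem 2.** Suppose $\mathcal S\ne\emptyset$, and let $\beta$ be any 1-form.

(a) The inclusion $\mathcal S_\beta\to\mathcal S$ is a weak homotopy equivalence, and $\theta:\mathcal S\to\Omega^1(M)$ is a surjective Serre fibration. In particular, every Spin(7)-structure is homotopic to a balanced one.

(b) In the $C^\alpha$ topology on $\mathcal S$, the subset $\mathcal S_\beta$ is dense if $0\le\alpha\le\frac12$. It is closed and nowhere dense if $\alpha>\frac12$.

Combining (a) with the existence criterion for Spin(7)-structures [LM, Theorem IV.10.7] gives the following.

**Corollary.** A closed 8-manifold admits a balanced Spin(7)-structure if and only if it is spin and, for one of its orientations, $p_1^2-4p_2+8\chi=0$.

Examples include $\mathbb{HP}^2$, $S^3\times S^5$ and all closed parallelizable 8-manifolds. The metric must be allowed to vary, since metrics of positive scalar curvature have no nonzero harmonic spinors.

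In [BMM], the structure defined by a unit harmonic spinor in dimension $4\le n\le 8$ is called *spin-harmonic*. We also settle existence in the remaining dimensions of this range.

**Theorem 3.** Let $(M^n,g)$ be a closed spin manifold with $4\le n\le7$. Let $\eta$ be a unit real spinor, positive if $n=4$. Then $(g,\eta)$ is homotopic through such pairs to a pair $(g',\eta')$ with $D_{g'}\eta'=0$. In particular, every closed spin manifold of dimension 5, 6 or 7 has a metric with a harmonic spinor of constant length 1.

### Method

In dimension 8, every unit positive spinor solves $(D+H\cdot)\eta=0$ for some 3-form $H$. In §3 we show that $D+H\cdot$ is a uniform limit of Riemannian Dirac operators of rapidly twisting metrics. In §4 we correct the resulting approximate solutions to exact ones.

The successive twists are modelled on Nash's spirals [N]. Downes, Levitin and Vassiliev [DLV] computed the second-order effect of metric perturbations, including helical ones, on the zero eigenvalue of the flat 3-torus. Lemma 4 localises that effect.

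## 2. Dirac operators on a fixed bundle

Let $n\ge4$. Fix a metric $g_0$ and a spin structure on $M^n$. Put $E=(TM,g_0)$, and let $S$ be the spinor bundle associated with an irreducible real Clifford module. Unit vectors act skew-symmetrically, with square $-1$. For $n=4,8$, let $S^\pm$ be the half-spinor bundles. Otherwise put $S^\pm=S$.

A *coframe* is an orientation-preserving isomorphism $e:TM\to E$. It gives a metric $g_e=e^*g_0$ whose spinor bundle is $S$. Write $\gamma_e$ for the resulting Clifford multiplication by forms on $M$, and $D_e$ for the Dirac operator.

A local oriented orthonormal frame $(\epsilon_i)$ of $E$, with a spin lift, trivialises $S$. The $\epsilon_i$ then act by constant matrices $\gamma_i$. Write $e=\sum e^i\otimes\epsilon_i$, and let $(e_i)$ be the frame dual to $(e^i)$. We use the standard formula
$$D_e=\sum_i\gamma_i\Big(e_i+\tfrac12\operatorname{div}e_i\Big)-\tfrac14\gamma_e\Big(\sum_i e^i\wedge de^i\Big). \tag{2}$$
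To check it, put $\Gamma_{ijk}=g_e(\nabla_{e_i}e_j,e_k)$, so that $D_e=\sum\gamma_ie_i+\frac14\sum\Gamma_{ijk}\gamma_i\gamma_j\gamma_k$. The terms with a repeated index give the divergence term. The others give the last term, because $\sum e^k\wedge de^k=-\sum\Gamma_{ijk}\,e^i\wedge e^j\wedge e^k$.

For a 1-form $\beta$, put $D_e^\beta=D_e-\gamma_e(\beta)$. For a positive function $f$, formula (2) gives the usual conformal covariance
$$D^\beta_{fe}\big(f^{-(n-1)/2}\psi\big)=f^{-(n+1)/2}D^\beta_e\psi .$$
Hence, if $\psi$ has no zeros,
$$D_e^\beta\psi=0\quad\Longrightarrow\quad D^\beta_{fe}\big(\psi/|\psi|\big)=0\quad\text{for } f=|\psi|^{2/(n-1)}. \tag{3}$$

## 3. Producing a 3-form by twisting the metric

### One twist

Let $t,y,z$ be three of the coordinates of a chart $O$. Let $a,b\in C_c^\infty(O)$ and $\mu\ge1$, and let $e$ be a coframe.

Apply Gram–Schmidt for $g_e$ to $dt,dy,dz$, followed by the other coordinate differentials. After changing the last sign if necessary, we obtain an oriented orthonormal basis $(e^i)$ over $O$. Put $\epsilon_i=e(e_i)$. Then
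$$e_2(t)=e_3(t)=0,\qquad dt\wedge dy\wedge dz=m\,dt\wedge e^2\wedge e^3,$$
where $m>0$ is a smooth function of $x\in O$ and $e(x)$. Set
$$u=\mu^{-1/2}a\cos\mu t,\qquad w=2m\mu^{-1/2}b\sin\mu t,\qquad c=\sqrt{1+u^2+w^2},$$
$$A=\begin{pmatrix}c+u&w\\ w&c-u\end{pmatrix}.$$
This matrix is symmetric, and $\det A=1$. Index its entries by $\{2,3\}$.

The *twist* of $e$ is $\tilde e=\sum\tilde e^i\otimes\epsilon_i$, where $\tilde e^k=\sum_lA_{kl}e^l$ for $k=2,3$, and $\tilde e^i=e^i$ otherwise. It equals $e$ outside the supports of $a$ and $b$, so it is a global coframe. It has the form
$$\tilde e(x)=\Phi\big(x,e(x),\xi(x)\big),\qquad \xi=\mu^{-1/2}(a\cos\mu t,\ b\sin\mu t). \tag{4}$$
Here $\Phi$ is smooth, depends only on the chosen coordinates, and satisfies $\Phi(x,e,0)=e$.

Fix local coordinates and trivialisations, and write $\partial$ for first derivatives on $M$. Call a quantity *basic* if it is a fixed smooth function of
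$$x,\quad e(x),\quad a(x),\quad b(x),\quad\cos\mu t,\quad\sin\mu t,\quad\mu^{-1/2}\in[0,1].$$
Call it *admissible* if it is an affine function of $(\partial e,\partial a,\partial b)$ with basic coefficients.

**Lemma 4.** We have
$$D_{\tilde e}=D_e+\gamma_e(ab\,dt\wedge dy\wedge dz)+\mu^{-1/2}Q,$$
where $Q$ is a first-order operator with basic leading coefficients and an admissible zero-order coefficient.

*Proof.* We compare the terms of (2) in the frame $(\epsilon_i)$. The matrices $A-I$ and $A^{-1}-I$ are $\mu^{-1/2}$ times basic matrices. This deals with the first-order terms.

The two metrics have the same volume form. Therefore, for $k=2,3$,
$$\operatorname{div}\tilde e_k-\operatorname{div}e_k=\sum_{l=2,3}\Big((A^{-1}-I)_{lk}\operatorname{div}e_l+e_l\big((A^{-1})_{lk}\big)\Big).$$
Since $e_2(t)=e_3(t)=0$, no derivative falls on the phase $\mu t$. So this difference is $\mu^{-1/2}$ times an admissible quantity. The other frame vectors are unchanged.

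Direct multiplication gives $(A\,dA)_{23}-(A\,dA)_{32}=2(u\,dw-w\,du)$. Hence
$$\sum_i\tilde e^i\wedge d\tilde e^i-\sum_ie^i\wedge de^i=-2(u\,dw-w\,du)\wedge e^2\wedge e^3+\sum_{k,l=2,3}(A^2-I)_{kl}\,e^k\wedge de^l .$$
Moreover,
$$u\,dw-w\,du=2mab\,dt+2\mu^{-1}\cos\mu t\,\sin\mu t\,\big(a\,d(mb)-mb\,da\big).$$
Thus $-\frac14\sum e^i\wedge de^i$ changes by $ab\,dt\wedge dy\wedge dz$ plus $\mu^{-1/2}$ times an admissible form. Replacing $\gamma_{\tilde e}$ by $\gamma_e$ causes another error of this type.

Finally, we return to a fixed trivialisation of $S$. This conjugates the operators by a matrix that is locally a smooth function of $(x,e(x))$, which preserves the stated form of $Q$. ∎

### Many twists

Let $P$ be a compact metric space. Let $e_p$, $\beta_p$ and $K_p$ be families of coframes, 1-forms and 3-forms. Fix 3-forms $\kappa_1,\dots,\kappa_r$. Write $\kappa(v)=\sum v_i\kappa_i$ for $v\in\mathbb R^r$, and let $B\subset\mathbb R^r$ be the closed unit ball.

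**Proposition 5.** Given $\varepsilon>0$, there are constants $J,\lambda_0$ and a family of coframes
$$\hat e=\hat e(p,v,s,\lambda),\qquad (p,v,s)\in P\times B\times[0,1],\quad\lambda\ge\lambda_0,$$
smooth in $(v,s)$ and equal to $e_p$ at $s=0$, with the following properties. Define $R$ by
$$D^{\beta_p}_{\hat e}=D^{\beta_p}_{e_p}+s^2\gamma_{e_p}\big(K_p+\kappa(v)\big)+R. \tag{5}$$
Then, with constants independent of $(p,v,s,\lambda)$:

(a) $\|\hat e-e_p\|_{C^{1/2}}<\varepsilon$.

(b) $\|\hat e-e_p\|_{C^k}\le C_k\,s\,\lambda^{Jk}$ for every $k$.

(c) The coefficients of $R$, and their $(v,s)$-derivatives of order at most 3, are bounded by $C\lambda^{-1/2}$.

(d) For any families of spinors $\psi_p,\zeta_p$, the function $F=\big((\partial_sR)|_{s=0}\,\psi_p,\zeta_p\big)_{L^2}$ satisfies $|F|+|\partial_vF|\le C_k\lambda^{-k}$ for every $k$.

Here and in §4, $L^2$ products and adjoints use the volume form of $g_{e_p}$.

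*Proof.* Using a finite atlas and a partition of unity, write every 3-form $K$ as
$$K=\sum_{j=1}^{J_0}h_j(K)\,dt_j\wedge dy_j\wedge dz_j .$$
The function $h_j(K)$ is pointwise linear in $K$ and is supported in a fixed compact subset of a chart $O_j$. Choose $\chi_j\in C_c^\infty(O_j)$ equal to 1 on that subset.

Repeat this list $N$ times, where $N$ is chosen below, and put $J=NJ_0$. For $1\le j\le J$ set
$$a_j=sN^{-1/2}\chi_j,\qquad b_j=sN^{-1/2}h_j\big(K_p+\kappa(v)\big).$$
Then
$$\sum_{j=1}^Ja_jb_j\,dt_j\wedge dy_j\wedge dz_j=s^2\big(K_p+\kappa(v)\big). \tag{6}$$
Let $e_{[0]}=e_p$, and let $e_{[j]}$ be the twist of $e_{[j-1]}$ with data $a_j,b_j$ and $\mu=\lambda^j$. Put $\hat e=e_{[J]}$. As in (4), write $e_{[j]}=\Phi_j(x,e_{[j-1]},\xi_j)$.

In this proof, $O(\cdot)$ denotes a uniform bound for a quantity together with its $(v,s)$-derivatives of order at most 3. The implied constant may depend on $N$. The phases do not depend on $(v,s)$, so $\xi_j=O(\lambda^{-j/2})$ and $\partial\xi_j=O(\lambda^{j/2})$.

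Fix a compact neighbourhood of the set of values of the $e_p$ in the bundle of isomorphisms $TM\to E$. By induction and the chain rule, for large $\lambda$ all $e_{[j]}$ take values in this neighbourhood, and
$$e_{[j]}-e_{[j-1]}=O(\lambda^{-j/2}),\qquad \partial e_{[j]}=O(\lambda^{j/2}). \tag{7}$$

*Proof of (c).* By (7), the error in Lemma 4 at step $j$ is $\lambda^{-j/2}O(\lambda^{(j-1)/2})=O(\lambda^{-1/2})$. Also $\gamma_{e_{[j]}}-\gamma_{e_p}=O(\lambda^{-1/2})$. Summing over $j$ and using (6) proves (c).

*Proof of (a).* Let $C_0$ denote constants independent of $N$. We have $|\xi_j|\le C_0N^{-1/2}\lambda^{-j/2}$ and $|\partial\xi_j|\le C_0N^{-1/2}\lambda^{j/2}$. Put $\delta_j=e_{[j]}-e_{[j-1]}$. Since $\Phi_j(x,e,0)=e$,
$$|\delta_j|\le C_0|\xi_j|,\qquad|\partial\delta_j|\le C_0\big(|\partial\xi_j|+|\xi_j|(1+|\partial e_{[j-1]}|)\big).$$
For $\lambda$ large in terms of $N$, (7) gives $1+|\partial e_{[j-1]}|\le\lambda^j$. Therefore
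$$|\delta_j|\le C_0N^{-1/2}\lambda^{-j/2},\qquad|\partial\delta_j|\le C_0N^{-1/2}\lambda^{j/2}.$$
Assume also $\lambda\ge4$. The values of $\sum\delta_j$ at two nearby points at distance $d$ then differ by at most
$$C_0N^{-1/2}\sum_j\min\big(\lambda^{-j/2},\,d\lambda^{j/2}\big)\le4C_0N^{-1/2}d^{1/2},$$
as one sees by splitting the sum at $\lambda^j=1/d$. Choose $N$ large, and then $\lambda_0$ large.

*Proof of (b).* The difference $\hat e-e_p$ is a fixed smooth function of $(x,e_p,\xi_1,\dots,\xi_J)$ that vanishes when all $\xi_j$ vanish. Since $\|\xi_j\|_{C^k}\le C_ks\lambda^{Jk}$, the chain rule gives (b).

*Proof of (d).* At $s=0$, every $e_{[j]}$ equals $e_p$. Hence
$$\dot e:=\partial_s\hat e|_{s=0}=\sum_j\lambda^{-j/2}\big(U_j\cos\lambda^jt_j+U'_j\sin\lambda^jt_j\big).$$
The sections $U_j,U_j'$ are independent of $\lambda$, affine in $v$, compactly supported in $O_j$, and uniformly bounded in every $C^k$.

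Let $\mathcal L_p$ be the linearisation at $e_p$ of $e\mapsto D_e^{\beta_p}\psi_p$. It is a differential operator with smooth coefficients that depend only on $p$. We have $F=(\dot e,\mathcal L_p^*\zeta_p)_{L^2}$. Repeated integration by parts in $t_j$, in the $j$-th summand, proves (d). ∎

## 4. Exact solutions

**Proposition 6.** Let $P$ be a compact metric space. Let $e_p$, $\beta_p$, $H_p$ be families of coframes, 1-forms and 3-forms, and let $\psi_p\in\Gamma(S^+)$ and $Z_p\in\Gamma(S^-)$ be families of spinors. Put
$$L_p=D^{\beta_p}_{e_p}+\gamma_{e_p}(H_p):\Gamma(S^+)\to\Gamma(S^-).$$
Assume that, for every $p$, we have $L_p\psi_p=0$ and:

$(*)$ If $\zeta\in\ker L_p^*$ is pointwise orthogonal to $\gamma_{e_p}(\Lambda^3)\psi_p$ and $L^2$-orthogonal to $Z_p$, then $\zeta=0$.

Then for each $\varepsilon>0$ there is a family $(e'_p,\psi'_p)$ with
$$D^{\beta_p}_{e'_p}\psi'_p\in\mathbb RZ_p,\qquad\|e'_p-e_p\|_{C^{1/2}}<\varepsilon,\qquad\|\psi'_p-\psi_p\|_{C^{1/2}}<\varepsilon,$$
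and with $(e_p',\psi_p')=(e_p,\psi_p)$ whenever $H_p=0$.

We will take $Z_p=0$ except in dimension 5.

*Proof.* Put $q=2n$, so that $W^{1,q}\subset C^{1/2}$. We often omit $p$, and we write $\gamma=\gamma_{e_p}$.

**Step 1: a right inverse.** For 3-forms $\kappa_1,\dots,\kappa_r$, consider
$$\Delta\zeta=LL^*\zeta+\sum_i\big(\zeta,\gamma(\kappa_i)\psi\big)_{L^2}\,\gamma(\kappa_i)\psi+(\zeta,Z)_{L^2}\,Z .$$
This operator is formally self-adjoint, and it is Fredholm of index 0 from $W^{k+2,q}$ to $W^{k,q}$. Its kernel consists of the $\zeta\in\ker L^*$ that are $L^2$-orthogonal to $Z$ and to all $\gamma(\kappa_i)\psi$.

Since $\ker L^*$ is finite-dimensional, $(*)$ lets us choose the $\kappa_i$ so that $\Delta$ is invertible at a given $p$. Invertibility is open in $p$ and persists when more forms are added. By compactness, one finite list works for all $p$. Fix such a list and define
$$G=L^*\Delta^{-1}:L^q\to W^{1,q},\qquad \zeta_i=\Delta^{-1}\big(\gamma(\kappa_i)\psi\big),\qquad \Pi f=\big((f,\zeta_i)_{L^2}\big)_{i=1}^r.$$
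The operators $G$ and $\Pi$ are norm-continuous in $p$, and the $\zeta_i$ are families of smooth spinors. For $f\in L^q$,
$$f=LGf+\gamma\big(\kappa(\Pi f)\big)\psi+(f,\Delta^{-1}Z)_{L^2}\,Z. \tag{8}$$

**Step 2: the amplitude.** Put
$$s(p)=\Big(\sum_{k\ge1}2^{-k}\min\big(1,\|H_p\|_{C^k}\big)\Big)^{1/4}\in[0,1].$$
This function is continuous and vanishes exactly where $H_p=0$. Set $K_p=s(p)^{-2}H_p$ where $s(p)>0$, and $K_p=0$ elsewhere. If $s(p)^4<2^{-k}$, then $\|K_p\|_{C^k}\le2^ks(p)^2$. So $K_p$ is continuous in $C^\infty$.

Apply Proposition 5 to $e_p,\beta_p,K_p$ and the $\kappa_i$. Let $\omega(\lambda)$ be the supremum of
$$\big|\Pi(\partial_sR)|_{s=0}\psi\big|+\big|\partial_v\Pi(\partial_sR)|_{s=0}\psi\big|$$
over all $p$, all $v$ and all frequencies $\lambda'\ge\lambda$. The function $\omega$ is nonincreasing. By (d), it decays faster than every power of $\lambda$.

Since $R=0$ at $s=0$, Taylor's formula and (c) give
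$$\|R\|+\|\partial_vR\|\le Cs\lambda^{-1/2},\qquad |\Pi R\psi|+|\partial_v\Pi R\psi|\le s\,\omega(\lambda)+Cs^2\lambda^{-1/2}. \tag{9}$$
The operator norms are from $W^{1,q}$ to $L^q$.

**Step 3: the frequency.** As $s(p)\to0$, we need $\lambda$ to grow fast enough that $\omega(\lambda)/s$ stays small, but slowly enough that $\hat e\to e_p$ smoothly. For $\lambda\ge\lambda_0+1$ put
$$\sigma(\lambda)=\exp(-\lambda)+\int_{\lambda-1}^{\lambda}\sqrt{\omega(\tau)}\,d\tau .$$
This function is positive, continuous and strictly decreasing. It satisfies $\sigma\ge\sqrt\omega$ and decays faster than every power of $\lambda$.

Let $\lambda_1\ge\lambda_0+1$ be a constant, to be chosen in Step 4. Where $s(p)>0$, define the continuous function
$$\lambda(p)=\min\{\lambda\ge\lambda_1:\sigma(\lambda)\le s(p)\}.$$
For small $s(p)$ we have $s(p)=\sigma(\lambda(p))$. Consequently,
$$\frac{\omega(\lambda(p))}{s(p)}\le\sqrt{\omega(\lambda_1)},\qquad\text{and}\qquad s(p)\lambda(p)^k\to0\ \text{ as }s(p)\to0,\ \text{ for every }k. \tag{10}$$

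**Step 4: a contraction.** Fix $p$ with $s=s(p)>0$, and take $\lambda=\lambda(p)$. Now $\hat e$ and $R$ depend only on $v$. By (5) and $L\psi=0$, for $\varphi\in W^{1,q}(S^+)$ we have
$$D^\beta_{\hat e(v)}(\psi+s\varphi)=sL\varphi+s^2\gamma(\kappa(v))\psi+s^2\,\Xi(\varphi,v), \tag{11}$$
where
$$\Xi(\varphi,v)=s\,\gamma(\kappa(v))\varphi+s^{-1}R(v)\varphi+s^{-2}R(v)\psi .$$
For $0<\rho\le1$, consider on the ball $\|\varphi\|_{W^{1,q}}+|v|\le\rho$ the map
$$\mathcal T(\varphi,v)=-\big(s\,G\,\Xi(\varphi,v),\ \Pi\,\Xi(\varphi,v)\big).$$

The first summand of $\Xi$ contributes to $\mathcal T$ a map of size at most $C\rho^2$ and Lipschitz constant at most $C\rho$. The other two summands contribute
$$-\big(GR\varphi+s^{-1}GR\psi,\ \ s^{-1}\Pi R\varphi+s^{-2}\Pi R\psi\big).$$
By (9) and (10), both the size and the Lipschitz constant of this map are at most $C\big(\lambda_1^{-1/2}+\sqrt{\omega(\lambda_1)}\big)$. The constants $C$ do not depend on $p$, $\rho$ or $\lambda_1$.

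Choose $\rho$ small and then $\lambda_1$ large. For every $p$ with $s(p)>0$, the map $\mathcal T$ then preserves the ball and has Lipschitz constant at most $\frac12$. Its fixed point $(\varphi_p,v_p)$ depends continuously on $p$. Put
$$e'_p=\hat e\big(p,v_p,s(p),\lambda(p)\big),\qquad\psi'_p=\psi_p+s(p)\varphi_p .$$
By (8) and (11),
$$D^{\beta_p}_{e'_p}\psi'_p=c_pZ_p,\qquad c_p=\big(s^2\Xi,\Delta^{-1}Z\big)_{L^2}. \tag{12}$$
Proposition 5(a) and the Sobolev embedding give the required $C^{1/2}$ bounds, provided $\rho$ was chosen small enough.

**Step 5: regularity and continuity.** Where $s(p)=0$, set $(e'_p,\psi'_p,c_p)=(e_p,\psi_p,0)$. Equation (12) holds there too.

By Proposition 5(b) and (10), $e'_p$ is continuous in $C^\infty$ on all of $P$. The spinor $\psi'_p$ is continuous in $W^{1,q}$, because $\varphi_p$ is bounded. The number $c_p$ is continuous, because $\|s^2\Xi\|_{L^q}\le Cs$.

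The operators $L'_p=D^{\beta_p}_{e'_p}$ are elliptic with smooth coefficients, so each $\psi'_p$ is smooth. As $p\to p_0$,
$$L'_p(\psi'_p-\psi'_{p_0})=c_pZ_p-c_{p_0}Z_{p_0}-(L'_p-L'_{p_0})\psi'_{p_0}\longrightarrow0\quad\text{in }C^\infty .$$
The elliptic estimates for $L'_p$ are locally uniform in $p$. Hence $\psi'_p\to\psi'_{p_0}$ in $C^\infty$. ∎

## 5. Spin(7)-structures

**Proof of Theorem 1.** The Spin(7) forms on $T_xM$ make up the homogeneous space $GL^+(8)/\mathrm{Spin}(7)$. So for nearby forms $\Omega,\Omega'$ there is a unique small endomorphism $X(\Omega,\Omega')$, orthogonal to the stabiliser algebra of $\Omega$ in the metric of $\Omega$, with $(\exp X)^*\Omega=\Omega'$. It depends smoothly on the pair and vanishes when $\Omega=\Omega'$. Thus two sufficiently $C^0$-close families are homotopic, through $(\exp\tau X)^*\Omega$, relative to the set where they agree.

Let $g_0$, the spin structure and the unit spinor $\eta\in\Gamma(S^+)$ be those defined by $\Omega_0$, the structure at $p=0$. For a large integer $l$, put
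$$e_p=\exp X(\Omega_0,\Omega_{p/l})\circ\exp X(\Omega_{p/l},\Omega_{2p/l})\circ\dots\circ\exp X(\Omega_{(l-1)p/l},\Omega_p).$$
Then $e_p^*\Omega_0=\Omega_p$. So $\Omega_p$ is the structure defined by the coframe $e_p$ and the fixed spinor $\eta$.

The stabiliser Spin(7) of $\eta$ acts irreducibly on $S^-\cong\mathbb R^8$. The equivariant map $\Lambda^3\to S^-$, $H\mapsto\gamma_{e_p}(H)\eta$, is nonzero, and hence surjective. Let $H_p$ be the pointwise solution of least norm of
$$\gamma_{e_p}(H_p)\eta=\tfrac78\gamma_{e_p}\big(\beta_p-\theta(\Omega_p)\big)\eta .$$
This is a family of smooth 3-forms, and $H_p=0$ whenever $\theta(\Omega_p)=\beta_p$. By (1),
$$\big(D_{e_p}^{7\beta_p/8}+\gamma_{e_p}(H_p)\big)\eta=0.$$
By surjectivity, condition $(*)$ holds with $Z_p=0$.

Proposition 6 gives a family $(e_p',\psi_p')$, as $C^{1/2}$-close to $(e_p,\eta)$ as we wish, with $D_{e'_p}^{7\beta_p/8}\psi'_p=0$. In particular, we may assume that $\psi_p'$ has no zeros. Let $\Omega'_p$ be the structure defined by the coframe $|\psi'_p|^{2/7}e'_p$ and the unit spinor $\psi'_p/|\psi'_p|$. By (3) and (1), $\theta(\Omega'_p)=\beta_p$.

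The form $\Omega'_p$ is a smooth pointwise function of $(e'_p,\psi'_p)$, and this function takes the value $\Omega_p$ at $(e_p,\eta)$. This gives the $C^{1/2}$ estimate, and it gives $\Omega'_p=\Omega_p$ where $H_p=0$. The first paragraph supplies the homotopy. ∎

**Proof of Theorem 2.** (a) Take $\beta_p=\beta$ in Theorem 1. Every map $(P,\partial P)\to(\mathcal S,\mathcal S_\beta)$ is then homotopic relative to $\partial P$ to a map into $\mathcal S_\beta$. This holds for all $k\ge0$, so the inclusion is a weak homotopy equivalence. In particular, $\theta$ is surjective.

Next, let $\beta_{p,\tau}$ be a family over $P\times[0,1]$, and suppose $\theta(\Omega_p)=\beta_{p,0}$. Apply Theorem 1 to $\Omega_{p,\tau}=\Omega_p$. The result is a lift of $\beta_{p,\tau}$ that equals $\Omega_p$ at $\tau=0$. This is the homotopy lifting property.

(b) Density for $\alpha\le\frac12$ follows from Theorem 1 with $k=0$.

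For closedness we may assume $\frac12<\alpha<1$. If $f$ and $h$ are supported in a fixed compact subset of a chart, then
$$\Big|\int f\,\partial_ih\Big|\le C\|f\|_{H^{1/2}}\|h\|_{H^{1/2}}\le C'\|f\|_{C^\alpha}\|h\|_{C^\alpha}.$$
In coordinates, each component of $\theta(\Omega)$ is a sum of terms $F(\Omega)\,\partial_i\Omega_I$ with $F$ smooth. Suppose that $\Omega_j\to\Omega$ in $C^\alpha$, with all these forms in $\mathcal S$. Then $F(\Omega_j)\to F(\Omega)$ in $C^\alpha$. The inequality shows that $\theta(\Omega_j)\to\theta(\Omega)$ as distributions. Hence $\mathcal S_\beta$ is closed.

It has empty interior because $\theta(\exp(f)\,\Omega)=\theta(\Omega)+df$ for every function $f$. ∎

**Remark.** The other pure class has no such existence theorem. A locally conformally parallel structure has closed Lee form [F], so on a closed simply connected manifold it is conformal to a structure with $d\Omega=0$. Since $\int\Omega\wedge\Omega>0$, this forces $b_4>0$. Thus $S^3\times S^5$ has balanced structures, but no parallel or locally conformally parallel ones.

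## 6. Lower dimensions

**Proof of Theorem 3.** Take $g_0=g$, $e=\mathrm{id}$ and $\beta=0$, and let $P$ be a point. Write $\iota$ for Clifford multiplication by the volume element of $E$.

*Dimensions 4, 6 and 7.* We claim that $I:=\gamma(\Lambda^3)\eta$ equals $S^-$ at each point.

For $n=4$ we have $\Lambda^3=\Lambda^1\iota$. So $I=\gamma(\Lambda^1)\eta$, which has dimension $4=\dim S^-$.

For $n=6,7$, the stabiliser of $\eta$ is $SU(3)$ or $G_2$ respectively. Under it, $S$ is the sum of the irreducible module $\mathbb R^n$ and a trivial module. The trivial module is $\langle\eta,\iota\eta\rangle$ for $n=6$ and $\langle\eta\rangle$ for $n=7$; see [BMM, §3].

The submodule $I$ contains the independent spinors $\gamma_1\gamma_2\gamma_k\eta$, $3\le k\le n$. So its dimension exceeds 2, and it contains $\mathbb R^n$. The invariant 3-form $\Theta=\langle\gamma(\cdot)\eta,\eta\rangle$ is nonzero, being up to sign the defining 3-form of the structure. Since $\langle\gamma(\Theta)\eta,\eta\rangle=|\Theta|^2$, the spinor $\gamma(\Theta)\eta$ is a nonzero invariant element of $I$. For $n=6$, the space $I$ is also preserved by $\iota$, and $\iota^2=-1$. The claim follows.

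We can therefore solve $(D+\gamma(H))\eta=0$ for a smooth 3-form $H$, and $(*)$ holds with $Z=0$. Proposition 6 and (3) give a coframe and a unit harmonic spinor arbitrarily $C^{1/2}$-close to $(e,\eta)$. Linear interpolation, followed by normalisation of the spinor, gives the homotopy.

*Dimension 5.* Here $\iota$ is a parallel orthogonal complex structure that commutes with Clifford multiplication. The group $\mathrm{Spin}(5)=Sp(2)$ is transitive on the unit sphere of the spinor module $\mathbb R^8$. For $\psi\ne0$ we therefore have $\gamma(\Lambda^2)\psi=\psi^\perp$. Since $\Lambda^3=\iota\Lambda^2$,
$$\gamma(\Lambda^3)\psi=(\iota\psi)^\perp. \tag{13}$$
Define a vector field $X_\psi$ by $g(X_\psi,Y)=\langle\gamma(Y)\psi,\iota\psi\rangle$. Differentiating gives, for any metric,
$$\operatorname{div}X_\psi=2\langle D\psi,\iota\psi\rangle. \tag{14}$$

The quadratic map $\psi\mapsto X_\psi$ is equivariant. It is not identically zero, because $\iota\gamma(Y)$ is symmetric and nonzero for $Y\neq0$. By homogeneity it defines a fibre bundle $S\setminus0\to TM\setminus0$.

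By Asimov's theorem [A], a nowhere vanishing vector field on a closed oriented Riemannian manifold of dimension at least 4 is homotopic, through such fields, to a divergence-free one. Apply this to $X_\eta$ and lift the homotopy. This deforms $\eta$, through nowhere vanishing spinors, to a spinor $\psi$ with $\operatorname{div}X_\psi=0$. By (13) and (14), there is a smooth 3-form $H$ such that $L\psi=0$, where $L=D+\gamma(H)$.

Take $Z=\iota\psi$. The operator $L$ is formally self-adjoint and commutes with $\iota$. By (13), a spinor $\zeta$ as in $(*)$ has the form $f\iota\psi$. Then $0=L\zeta=\gamma(df)\iota\psi$, so $f$ is constant. Orthogonality to $Z$ gives $f=0$. Thus $(*)$ holds.

Proposition 6 gives $(e',\psi')$ close to $(e,\psi)$ with $D_{e'}\psi'=c\,\iota\psi$ for a constant $c$. Integrating (14) for $(e',\psi')$ gives $c\int\langle\psi,\psi'\rangle=0$. The integral is positive, so $c=0$. Now apply (3). Linear interpolation, conformal rescaling and normalisation of the spinor complete the homotopy.

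Finally, for $n=5,6,7$ the bundle $S$ has rank $8>n$, so it always has a unit section. This proves the last assertion. ∎

## References

[A] D. Asimov, *Homotopy to divergence-free vector fields*, Topology 15 (1976).

[B] C. Bär, *Metrics with harmonic spinors*, Geom. Funct. Anal. 6 (1996).

[BMM] G. Bazzoni, L. Martín-Merchán, V. Muñoz, *Spin-harmonic structures and nilmanifolds*, arXiv:1904.01462.

[CN] D. Crowley, J. Nordström, *New invariants of $G_2$-structures*, Geom. Topol. 19 (2015).

[CSS] D. Crowley, T. Schick, W. Steimle, *Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets*, arXiv:1612.04660.

[DLV] R. J. Downes, M. Levitin, D. Vassiliev, *Spectral asymmetry of the massless Dirac operator on a 3-torus*, arXiv:1306.5689.

[F] M. Fernández, *A classification of Riemannian manifolds with structure group Spin(7)*, Ann. Mat. Pura Appl. 143 (1986).

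[Fa] S. Farinelli, *Riemannian metrics and harmonic sections of spinor bundles*, arXiv:1204.3248.

[Fo] U. Fowdar, *$S^1$-quotient of Spin(7)-structures*, arXiv:1909.03962.

[H] N. Hitchin, *Harmonic spinors*, Adv. Math. 14 (1974).

[I] S. Ivanov, *Connection with torsion, parallel spinors and geometry of Spin(7) manifolds*, arXiv:math/0111216.

[LM] H. B. Lawson, M.-L. Michelsohn, *Spin Geometry*, Princeton University Press, 1989.

[Ma] L. H. Mayther, *Relative h-principles for closed stable forms*, arXiv:2309.08721.

[MC] F. Martín Cabrera, *On Riemannian manifolds with Spin(7)-structure*, Publ. Math. Debrecen 46 (1995).

[MM] L. Martín-Merchán, *Spinorial classification of Spin(7) structures*, arXiv:1803.08734.

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).
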